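\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
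\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\re}{Re}

\title{On the Zeros and Poles of the\\ Mirabolic Trace Formula for $\mathfrak{gl}(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The mirabolic trace formula for $\mathfrak{gl}(n)$ proposed by Cheng is proved over every global field, with an arbitrary character twist and with a functional equation. In characteristic $0$ or greater than $n$, its greatest common divisor over all test functions is shown to be that of the zeta functions of the \'etale algebras of degree $n$. It follows that Dedekind's conjecture in degrees at most $n$ implies that the adjoint $L$-function of every cuspidal representation of $\GL(n)$ over a number field is entire.
\end{abstract}

\tableofcontents

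\section{Introduction}

Let $F$ be a global field with ring of adeles $\A$, and let $G=\GL(n)$ and $\fg=\mathfrak{gl}(n)$. For a Schwartz function $f$ on $\fg(\A)$, the kernel
\[
\cK(g;f)=\sum_{X\in\fg(F)}f(g^{-1}Xg)
\]
does not change when $f$ is replaced by its Fourier transform. Chaudouard \cite{C02} turned this symmetry into a trace formula by truncating the kernel in the manner of Arthur \cite{A78}. Another approach, which Zagier \cite{Z81} and Jacquet--Zagier \cite{JZ87} developed for the group $\GL(2)$, is to study
\begin{equation}\label{formal}
\int_{\A^\times G(F)\backslash G(\A)}\cK(g;f)\Eis(g,s)\dd g,
\end{equation}
where $\Eis(g,s)$ is a mirabolic Eisenstein series, possibly twisted by a Hecke character $\chi$. An elliptic class contributes to \eqref{formal} a multiple of the zeta function of an extension $E/F$ of degree $n$. The other classes give divergent integrals in general.

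Cheng \cite{Ch20} attached a zeta integral $I_\fo(s)$ to every conjugacy class $\fo\subset\fg(F)$, with $\chi=1$. The main theorem of that paper states that $I(s)=\sum_\fo I_\fo(s)$ converges for $\re s>1$, continues to a sum of entire multiples of zeta functions, and is invariant under the Fourier transform of $f$. As a note at the head of \cite{Ch20} explains, the proof rests on a divergent sum over parabolic subgroups, and we know of no subsequent repair. A functional equation is asserted there without proof. Moreover, the zeta functions in question have arguments such as $2s$ and $3s-1$, so that the statement allows poles throughout the interval $[0,1]$.

On the group, Yang \cite{Y26} has obtained a coarse Jacquet--Zagier formula for all $n$, with continuation in $s$ when $\chi^j\neq1$ for $1\leq j\leq n$. For $n\leq4$, Yang \cite{Y21} analyzed the singular terms for all $\chi$, and deduced that the adjoint $L$-functions of $\GL(3)$ and $\GL(4)$ are entire. Jacquet and Zagier had suggested that, for every $n$, this holomorphy should follow from Dedekind's conjecture that $\zeta_E/\zeta_F$ is entire. Flicker \cite{F92} gave an argument for representations with a supercuspidal component, but it uses a lemma later found to be incorrect; see the introduction of \cite{Y26}, where the converse implication is proved. To our knowledge the implication itself has remained open for $n\geq5$.

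In this paper we prove Cheng's formula for all $n$ and $\chi$, and we determine the zeros and poles which it is forced to have. For a Schwartz function $\phi$ on $\fg(\A)\times\A^n$, let $\widehat\phi$ and $\phi^\dagger$ be the two partial Fourier transforms defined in \eqref{fourier}. Then
\begin{equation}
I(s;\phi,\chi)=I(s;\widehat\phi,\chi)=I(1-s;\phi^\dagger,\chi^{-1}).
\tag{Theorem \ref{main}(ii)}
\end{equation}
If $F$ has characteristic $0$ or greater than $n$, then at every $s_0\in\C$
\begin{equation}
\min_\phi\ \ord_{s_0}I(s;\phi,\chi)=\min_{E}\ \ord_{s_0}\Lambda_E(s,\chi).
\tag{Theorem \ref{main}(iii)}
\end{equation}
Here $E$ runs over the \'etale $F$-algebras of degree $n$, and $\Lambda_E(s,\chi)$ is the completed $L$-function of $\chi\circ\mathrm N_{E/F}$. Thus all the poles inside the critical strip cancel, and the singular classes vanish, in total, wherever all the regular semisimple ones do. The appendix deduces that
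\begin{equation}
\ord_{s_0}\Lambda\big(s,(\pi\otimes\chi)\times\widetilde\pi\big)\geq\min_E\ \ord_{s_0}\Lambda_E(s,\chi)
\tag{Theorem \ref{rankin}}
\end{equation}
for every unitary cuspidal representation $\pi$ of $\GL(n)$ over a number field. This gives the implication suggested by Jacquet and Zagier.

Section \ref{sec:slopes} regularizes \eqref{formal} by means of Harder--Narasimhan slopes, in a way which preserves both symmetries. Section \ref{sec:classes} identifies the result with $\sum_\fo I_\fo(s)$. The algebraic step in that section, an unfolding along cyclic subspaces followed by Poisson summation, is Cheng's. Taking the constant term of a truncated integral goes back to Zagier \cite{Z81b}, and one-sided bounds on slopes were used by Schiffmann \cite{S16} to count bundles with endomorphisms. Section \ref{sec:zeros} determines the orders of vanishing. Its plan of descent followed by Fourier invariance is modelled on the work of Chaudouard--Zydor \cite{CZ21} on the Jacquet--Rallis formula, and playing homogeneity against the Fourier transform is a familiar local technique, as in \cite{AGRS10}.

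\section{Preliminaries and an example}

\paragraph{Notation}
Let $V$ be the space of row vectors of length $n$. The group $G$ acts on $\fg\times V$ by $(X,v)\cdot g=(g^{-1}Xg,vg)$. Write $p_X\in F[t]$ for the characteristic polynomial of $X$, write $[H]=H(F)\backslash H(\A)$, and let $K\subset G(\A)$ be the standard maximal compact subgroup. Vector spaces and unipotent groups over $\A$ carry the measures for which the rational points have covolume one. Haar measures on general linear groups are fixed arbitrarily.

Fix a non-trivial character $\psi$ of $\A/F$, a unitary character $\chi$ of $\A^\times/F^\times$, and an idele $a$ with $|a|=e^\tau>1$. Put
\[
\sigma=\re s,\qquad \chi_s=\chi|\cdot|^s,\qquad \omega_s=\chi_s\circ\det .
\]
For $\phi\in\cS(\fg(\A)\times V(\A))$ put
\begin{equation}\label{fourier}
\begin{aligned}
\widehat\phi(X,v)&=\int_{\fg(\A)}\phi(Y,v)\overline\psi(\tr XY)\dd Y,\\
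\phi^\dagger(X,v)&=\int_{V(\A)}\phi({}^tX,w)\overline\psi(v\,{}^tw)\dd w .
\end{aligned}
\end{equation}
We use freely the fact that a bounded function on $\A^d$, compactly supported in the finite variables and rapidly decreasing in the archimedean ones, is dominated by a non-negative Schwartz function.

In estimates, $N>0$ is arbitrary, while $c$ is a constant which is independent of $N$, $s$ and $\phi$ and may increase from line to line. Implied constants may depend on $N$. They are uniform when the test function stays in a bounded set.

\paragraph{Heights and slopes}
At a place $\wp$, let $\|\cdot\|_\wp$ be the maximum norm, the Euclidean norm or the square of the Hermitian norm, according as $\wp$ is finite, real or complex. For an adelic vector $x$ put
\[
\|x\|=\prod_\wp\|x_\wp\|_\wp,\qquad \hgt(x)=\prod_\wp\max(1,\|x_\wp\|_\wp).
\]
A polynomial map $Q$ of degree $d$ satisfies $\hgt(Q(x))\ll\hgt(x)^d$. A compact set of adelic linear automorphisms changes $\hgt$ by a bounded factor.

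For $g\in G(\A)$ and a subspace $W\subset V(F)$ with basis $w_1,\dots,w_j$, put $h_g(W)=\log\|w_1g\wedge\dots\wedge w_jg\|$. The lower convex hull of the points $(\dim W,h_g(W))$ is the Harder--Narasimhan polygon of $g$. Its slopes on the successive unit intervals are denoted by
\[
\mu_{\min}(g)=\mu_1(g)\leq\dots\leq\mu_n(g)=\mu_{\max}(g).
\]
Put $\mu^+=\max(0,\mu_{\max})$, $\mu^-=\max(0,-\mu_{\min})$ and $|\mu|=\max(\mu^+,\mu^-)$. The slopes of an element of a product of general linear groups are those of all its components. The following facts are standard; see \cite{HN75,G84}.
\begin{itemize}
\item[(S1)] The slopes are functions on $[G]/K$, with sum $\log|\det g|$. They satisfy $\mu_j(ag)=\mu_j(g)+\tau$ and $\mu_j({}^tg^{-1})=-\mu_{n+1-j}(g)$.
\item[(S2)] Let $P=MU$ be the stabilizer of a coordinate subspace $W$ of dimension $j$, where $0<j<n$. Write $g=umk$, and let $m'$ and $m''$ be the components of $m$ on $W$ and $V/W$. Then
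\[
\mu_{\min}(m)\leq\mu_{\min}(g),\qquad \mu_{\max}(m'')\leq\mu_{\max}(g)\leq\mu_{\max}(m).
\]
If $\mu_{\max}(m')<\mu_{\min}(m'')$, then $g$ and $m$ have the same slopes. The set of such $g$, taken modulo $P(F)$, maps bijectively onto $\{g\in[G]:\mu_j(g)<\mu_{j+1}(g)\}$.
\item[(S3)] By reduction theory there is a compact set $\Omega$ such that every $g$ lies in $G(F)\,\mathrm{diag}(a^{i_1},\dots,a^{i_n})\,\Omega$, for integers with $i_j\tau=\mu_j(g)+O(1)$. In particular the volume of $\{g\in[G]:|\mu|(g)\leq x\}$ grows polynomially in $x$.
\end{itemize}
Since the slopes add up to $\log|\det g|$, we have
\begin{equation}\label{detbound}
|\det g|\leq e^{(n+1)\mu^+(g)-|\mu|(g)} .
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] Let $R$ be a rational representation of a product $M$ of general linear groups, and let $\varphi\in\cS(R(\A))$. Then, with $c$ depending only on $R$,
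\[
\sum_{\xi\in R(F)}|\varphi(\xi\cdot m)|\hgt(\xi\cdot m)^N\ll e^{c|\mu|(m)} .
\]
\item[(b)] If $w_1,\dots,w_n$ is a basis of $V(F)$, then $e^{\mu^+(g)}\leq\max_i\hgt(w_ig)$.
\item[(c)] For a non-zero rational vector $v$ and a non-zero rational matrix $B$ of the appropriate sizes,
\[
\hgt(vm'')\geq e^{\mu_{\min}(m'')},\qquad \hgt(m'^{-1}Bm'')\gg e^{\mu_{\min}(m'')-\mu_{\max}(m')} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By (S3) we may suppose that $m$ is diagonal, provided that $\varphi$ is allowed to vary in a bounded set. In a basis of weight vectors, dominate $|\varphi|\hgt^N$ by a product of Schwartz functions $\varphi_1\geq0$ of one variable. Then use $\sum_{\xi\in F}\varphi_1(\xi b)\ll1+|b|^{-1}$ for $b\in\A^\times$.

(b) The slope $\mu_{\max}(g)$ is the maximum of $(h_g(V)-h_g(W))/\dim(V/W)$ over $W\neq V$. Complete a basis of $W$ by some of the $w_i$ and apply Hadamard's inequality.

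(c) The first inequality follows from the definition of the polygon. For the second we may suppose by (S3) that $m'$ and $m''$ are diagonal. A non-zero entry of $m'^{-1}Bm''$ is then an idele whose norm has the required lower bound.
\end{proof}

\paragraph{Parabolic Fourier coefficients}
Let $V=W_1\oplus W_2\oplus\cdots$ be a decomposition into blocks of consecutive coordinates. Let $P=MU$ be the stabilizer of the flag $W_1\subset W_1\oplus W_2\subset\cdots$, with $M=\prod_j\GL(W_j)$. Normalize the measure on $K$ so that $\mathrm dg=\delta_P(m)^{-1}\dd u\dd m\dd k$ for $g=umk$, where $\delta_P$ is the modulus character. Put $\fu^*=\bigoplus_j\mathrm{Hom}(W_j,W_{j+1})\subset\fg$. For an adelic point $\xi=(A,B,v)$ of $\fm\times\fu^*\times V$ define
\[
\phi_P(g;\xi)=\int_{\fu(\A)}\phi\big((A+Z,v)\cdot g\big)\overline\psi(\tr BZ)\dd Z .
\]
The functions $\phi_P(k;\cdot)$ with $k\in K$ form a bounded set of Schwartz functions. A change of variable gives
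\begin{equation}\label{equivariance}
\phi_P(mg;\xi)=\delta_P(m)\phi_P(g;\xi\cdot m),\qquad \xi\cdot m=(m^{-1}Am,m^{-1}Bm,vm).
\end{equation}
Conjugating $A+Z$ by $u\in U(\A)$ preserves $\mathrm dZ$ and adds $\tr(B[A,u-1])$ to $\tr BZ$. Hence $\phi_P(g;\xi)$ is left $U(\A)$-invariant whenever $AB=BA$ and $v\in W_1(\A)$.

\paragraph{The mirabolic orbital integrals}
A \emph{chain} is a sequence $\bp=(p_1,\dots,p_r)$, with $r\geq0$, of non-constant monic polynomials such that $p_r\mid\dots\mid p_1$ and $\sum\deg p_j\leq n$. It determines a decomposition
\[
V=W_1\oplus\dots\oplus W_r\oplus V^\circ,\qquad W_j=F[t]/(p_j),
\]
in which $W_j$ has the basis $1,t,t^2,\dots$, and hence a parabolic subgroup $P=MU$. Let $X_\bp\in\fm(F)$ be multiplication by $t$ on each $W_j$ and zero on $V^\circ$. Let $Y_\bp\in\fu^*(F)$ be the sum of the natural surjections $W_j\to W_{j+1}$ for $j<r$, and let $e=1\in W_1$. The matrices $X_\bp$ and $Y_\bp$ commute.

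The chain is \emph{complete} if $V^\circ=0$. By the theory of invariant factors, complete chains correspond bijectively to conjugacy classes $\fo\subset\fg(F)$.

\begin{definition}\label{def}
For the class $\fo$ with complete chain $\bp$, put
\begin{align}
I_\fo(s;\phi,\chi)&=\int_{U(\A)\backslash G(\A)}\phi_P(g;X_\bp,Y_\bp,e)\,\omega_s(g)\dd g\label{Io}\\
&=\int_K\int_{M(\A)}\phi_P\big(k;(X_\bp,Y_\bp,e)\cdot m\big)\omega_s(mk)\dd m\dd k .\label{IoM}
\end{align}
For a monic polynomial $p$ of degree $n$, let $I_p$ be the sum of the $I_\fo$ over the finitely many classes with characteristic polynomial $p$. Let $I=\sum_pI_p$.
\end{definition}

Convergence will be proved in Section \ref{sec:classes}. The integral \eqref{Io} is unchanged when $(P,X_\bp,Y_\bp,e)$ is replaced by a translate under $G(F)$. For $\chi=1$ and $\phi=f\otimes\Phi$, the expression \eqref{IoM} is the integral attached to $\fo$ in \cite[Definition 4.1]{Ch20}, after unfolding the sum over $M(F)$. We usually omit $\chi$ from the notation.

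\paragraph{Zeta functions of \'etale algebras}
For a product $E=\prod E_i$ of finite separable extensions of $F$, let $\Lambda_E(s,\chi)$ be the product of the completed Hecke $L$-functions of the characters $\chi\circ\mathrm N_{E_i/F}$. By \cite{T50}, the Tate integrals over $\A_E^\times$ are entire multiples of $\Lambda_E(s,\chi)$, and at any given point some such multiple is non-zero. The zeros of $\Lambda_E(s,\chi)$ lie in $0<\sigma<1$. Put
\[
\kappa_n(s_0)=\min_{[E:F]=n}\ord_{s_0}\Lambda_E(s,\chi).
\]
If $\chi_{s_0}$ or $\chi_{s_0-1}$ has finite order $d$, then $\kappa_n(s_0)=-\lfloor n/d\rfloor$. Indeed, by class field theory, $E_i$ contributes a pole exactly when it contains the corresponding cyclic extension of degree $d$. At all other points $\kappa_n\geq0$. The function $\kappa_n$ has discrete support, contained in $0\leq\sigma\leq1$. Fix a meromorphic function $\Lambda_n(s,\chi)$ with divisor $\kappa_n$. It is the greatest common divisor of the $\Lambda_E(s,\chi)$.

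\paragraph{The nilpotent classes of $\mathfrak{gl}(2)$}
Let $F=\mathbb Q$, $n=2$ and $\chi=1$. Let $\phi$ be the product over all coordinates of the standard self-dual function $\varphi\in\cS(\A)$, whose Tate integral is the completed Riemann zeta function $\Lambda(s)$. With the standard measures, the chains $(t^2)$ and $(t,t)$ give
\[
I_{t^2}(s;\phi)=\iint\varphi(m_1)\varphi(m_2/m_1)\big(|m_1|^{-1}+1\big)|m_1m_2|^s\dd^\times m_1\dd^\times m_2 ,
\]
which equals $\Lambda(s)\Lambda(2s-1)+\Lambda(s)\Lambda(2s)$; compare \cite{JZ87,Ch20}. Each term has a pole at $s=\frac12$. Their sum is regular there, is symmetric under $s\mapsto1-s$, and vanishes at the zeros of $\Lambda(s)$. Theorem \ref{main} extends these three observations to all $n$, $p$ and $\phi$.

\section{Regularization by slopes}\label{sec:slopes}

\paragraph{Theta series in the cusp}
For a monic polynomial $p$ of degree $n$ and $g\in[G]$, put
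\[
\theta_p(g;\phi)=\sum_{\substack{X\in\fg(F)\\ p_X=p}}\ \sum_{v\in V(F)}\phi\big((X,v)\cdot g\big).
\]
The vector $v=0$ is included. Poisson summation in $X$ and in $v$ gives
\begin{equation}\label{poisson}
\sum_p\theta_p(g;\phi)=\sum_p\theta_p(g;\widehat\phi),\qquad
\theta_p(g;\phi)=|\det g|^{-1}\theta_p({}^tg^{-1};\phi^\dagger).
\end{equation}

\begin{lemma}\label{cusp}
Let $P$, $W$ and $g=umk$ be as in (S2). We also allow $W=0$, in which case $P=G$ and $\mu^+(m')=0$. Put
\[
\theta_{p,W}(m,k)=\sum_{\substack{A\in\fm(F)\\ p_A=p}}\ \sum_{v\in W(F)}\phi_P\big(k;(A,0,v)\cdot m\big).
\]
This function is unchanged when $m''$ is multiplied by $a$. If $x>0$ and $\mu_{\min}(m'')\geq\mu^+(m')+x$, then
\[
\sum_p\big|\theta_p(g;\phi)-\delta_P(m)\theta_{p,W}(m,k)\big|\ll e^{c|\mu|(g)-Nx}.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. If $v\notin W$, or if $X$ does not preserve $W$, apply Lemma \ref{basic}(c) to the image of $v$ in $V/W$, or of $X$ in $\mathrm{Hom}(W,V/W)$. It gives $\hgt((X,v)\cdot g)\gg e^x$. By Lemma \ref{basic}(a), all these terms together satisfy the required bound.

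In the remaining terms $v\in W$ and $X=A+Z$, where $A\in\fm(F)$, $Z\in\fu(F)$ and $p_X=p_A$. Poisson summation gives
\begin{multline*}
\sum_{Z\in\fu(F)}\phi\big((A+Z,v)\cdot umk\big)\\
=\delta_P(m)\sum_{B\in\fu^*(F)}\phi_P\big(k;(A,B,v)\cdot m\big)\,\psi\big(\tr B[A,u-1]\big).
\end{multline*}
The terms with $B=0$ make up $\delta_P(m)\theta_{p,W}(m,k)$. Those with $B\neq0$ are bounded by Lemma \ref{basic}(a) and (c), because $|\mu|(m)=|\mu|(g)$ and $\delta_P(m)\leq e^{c|\mu|(m)}$.
\end{proof}

\paragraph{The regularized integral}
Define
\[
\cZ_p(s,z,z';\phi)=\int_{[G]}\theta_p(g;\phi)\,\omega_s(g)\,e^{-z\mu^+(g)-z'\mu^-(g)}\dd g
\]
and
\[
\Delta(s,z,z')=\prod_{j=1}^n\big(1-\chi_s(a)^je^{-\tau z}\big)\big(1-\chi_{s-1}(a)^{-j}e^{-\tau z'}\big).
\]

\begin{proposition}\label{continuation}
The integrals $\cZ_p$ and their sum over $p$ converge absolutely if $\re z>c+\max(\sigma,n\sigma)$ and $\re z'>c-\min(\sigma,n\sigma)$. Each $\Delta\cZ_p$ extends to a holomorphic family of tempered distributions parametrized by $\C^3$. The series $\sum_p|\Delta\cZ_p|$ converges locally uniformly, and its sum is locally bounded uniformly for $\phi$ in a bounded set.
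\end{proposition}

\begin{proof}
It suffices to integrate over the part of $[G]$ on which exactly $l$ slopes are non-positive, for a fixed $l$ with $0\leq l\leq n$. Let $x_1,\dots,x_n\geq0$ be the successive gaps in the sequence
\[
\mu_1\leq\dots\leq\mu_l\leq0<\mu_{l+1}\leq\dots\leq\mu_n .
\]
Then $|\det g|^se^{-z\mu^+-z'\mu^-}=e^{y\cdot x}$, where $y_j$, together with a constant $\alpha_j$ used below, is given by
\[
(y_j,\alpha_j)=
\begin{cases}
\big(-js-z',\ e^{j\tau}\chi(a)^{-j}\big)&\text{if }j\leq l,\\[2pt]
\big((n+1-j)s-z,\ \chi(a)^{n+1-j}\big)&\text{if }j>l.
\end{cases}
\]
Let $\nu_p$ be the image of the measure $\theta_p(g;\phi)\chi(\det g)\dd g$ under $g\mapsto x\in\R^n$. Our integral is the Laplace transform $\int e^{y\cdot x}\dd\nu_p(x)$. Let $\mathcal B_x$ be the unit ball centred at $x$. Lemma \ref{basic}(a) and (S3) give $\sum_p|\nu_p|(\mathcal B_x)\ll e^{c|x|}$, which proves the first assertion.

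Let $\mathsf T_j$ be the push-forward by the translation which adds $\tau$ to $x_j$. We claim that
\begin{equation}\label{difference}
\sum_p\big|(1-\alpha_j\mathsf T_j)\nu_p\big|(\mathcal B_x)\ll e^{c|x|-Nx_j}\qquad\text{if }x_j>\tau+1 .
\end{equation}
Suppose that $j>l$, and take $\dim W=j-1$. By (S2), the restriction of $\nu_p$ to $\{x_j>0\}$ is the image of
\[
\theta_p(umk;\phi)\,\delta_P(m)^{-1}\chi(\det mk)\dd u\dd m\dd k
\]
from a region of $P(F)\backslash G(\A)$ on which $\mu_{\min}(m'')=\mu^+(m')+x_j$. By Lemma \ref{cusp} we may replace $\theta_p\delta_P^{-1}$ by $\theta_{p,W}$, with an error allowed in \eqref{difference}. Multiplication of $m''$ by $a$ fixes $\theta_{p,W}$, adds $\tau$ to $x_j$, fixes the other gaps, and multiplies $\chi(\det m)$ by $\alpha_j$. So the measure obtained from $\theta_{p,W}$ is annihilated by $1-\alpha_j\mathsf T_j$ on $\{x_j>\tau\}$, which proves \eqref{difference}.

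Suppose that $j\leq l$, and put $g^*={}^tg^{-1}$. By \eqref{poisson},
\[
\theta_p(g;\phi)\chi(\det g)=\theta_p(g^*;\phi^\dagger)\,|\det g^*|\,\chi(\det g^*)^{-1}.
\]
Increasing $x_j$ raises the $j$ largest slopes of $g^*$. The same argument therefore applies to $g^*$ and $\phi^\dagger$, with $\dim W=n-j$, and the multiplier is again $\alpha_j$.

Now put $\nu_p'=\prod_j(1-\alpha_j\mathsf T_j)\nu_p$, which is supported in $\R_{\geq0}^n$. To estimate it near a large point $x$, choose $j$ with $x_j$ maximal, expand the factors of index different from $j$, and apply \eqref{difference} to each of the $2^{n-1}$ terms. As $x_j\gg|x|$ and $N$ is arbitrary, we obtain $\sum_p|\nu_p'|(\mathcal B_x)\ll e^{-N|x|}$ for every $N$. Hence
\[
\prod_j(1-\alpha_je^{\tau y_j})\int e^{y\cdot x}\dd\nu_p(x)=\int e^{y\cdot x}\dd\nu_p'(x)
\]
is entire in $y$, and is summable over $p$ as asserted. The product on the left consists of $n$ of the factors of $\Delta$. The uniformity on bounded sets gives continuity in $\phi$.
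\end{proof}

The zeros of $\Delta(s,0,0)$ lie on the lines $\sigma=0$ and $\sigma=1$. We may therefore define meromorphic functions
\[
J_p(s;\phi,\chi)=\cZ_p(s,0,0;\phi),\qquad J=\sum_pJ_p ,
\]
which are holomorphic off these lines. The map $g\mapsto{}^tg^{-1}$ preserves $\mathrm dg$ and exchanges $\mu^+$ and $\mu^-$. Thus \eqref{poisson} and analytic continuation give
\begin{equation}\label{symmetries}
J(s;\phi,\chi)=J(s;\widehat\phi,\chi),\qquad J_p(s;\phi,\chi)=J_p(1-s;\phi^\dagger,\chi^{-1}).
\end{equation}
For large $\sigma$, these functions can be computed by a one-sided truncation.

\begin{lemma}\label{constant}
Fix $s$ with $\sigma>c$ and a set $\mathcal P$ of monic polynomials of degree $n$. For $T\geq0$ put
\[
\Theta(T)=\int_{\{g\in[G]\,:\,\mu_{\max}(g)\leq T\}}\ \sum_{p\in\mathcal P}\theta_p(g;\phi)\,\omega_s(g)\dd g .
\]
Suppose that $\Theta(T)=C_0+\sum_{j=1}^nC_j(T)+o(1)$ as $T\to\infty$, where $C_0$ is constant and the other $C_j$ are locally bounded measurable functions with $C_j(T+\tau)=\chi_s(a)^jC_j(T)$. Then $\sum_{p\in\mathcal P}J_p(s;\phi)=C_0$.
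\end{lemma}

\begin{proof}
By Lemma \ref{basic}(a) and \eqref{detbound}, the integral $\Theta(T)$ converges absolutely and is locally bounded in $T$. For $\re z$ large, Fubini's theorem gives
\[
\sum_{p\in\mathcal P}\cZ_p(s,z,0;\phi)=z\int_0^\infty\Theta(T)e^{-zT}\dd T .
\]
For $j\geq1$ the term $C_j$ contributes
\[
z\big(1-\chi_s(a)^je^{-\tau z}\big)^{-1}\int_0^\tau C_j(T)e^{-zT}\dd T,
\]
which is meromorphic in $z$ and vanishes at $z=0$. The contribution of the bounded function $C_0+o(1)$ is holomorphic for $\re z>0$, and tends to $C_0$ as $z\to0^+$.
\end{proof}

\section{Contributions from the conjugacy classes}\label{sec:classes}

\paragraph{Partially unfolded integrals}
Fix $p$, and consider the finitely many chains $\bp=(p_1,\dots,p_r)$ with $p_1\cdots p_r\mid p$. Put $G^\circ=\GL(V^\circ)$. Consider the pairs $(X^\circ,w)\in\fg^\circ(F)\times V^\circ(F)$ such that
\[
p_1\cdots p_r\,p_{X^\circ}=p,\qquad w\,p_r(X^\circ)=0,
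\]
the second condition being omitted if $r=0$. To such a pair attach the triple
\[
\xi=\begin{cases}(X_\bp+X^\circ,\ Y_\bp+Y_w,\ e)&\text{if }r\geq1,\\ (X^\circ,\ 0,\ w)&\text{if }r=0,\end{cases}
\]
where $Y_w:W_r\to V^\circ$ sends $t^i$ to $w(X^\circ)^i$. The first two entries of $\xi$ commute. Let $\Xi_\bp$ be the set of these triples. It is stable under $G^\circ(F)$.

For $T\geq0$, let $\mathbf 1_\bp^T(umk)$ be the characteristic function of the condition $\mu_{\max}(m^\circ)\leq T$, where $m^\circ$ is the component of $m$ in $G^\circ(\A)$. If $\bp$ is complete, put $\mathbf 1_\bp^T=1$. Define
\[
\Theta_\bp(T)=\int_{G^\circ(F)U(\A)\backslash G(\A)}\ \sum_{\xi\in\Xi_\bp}\phi_P(g;\xi)\,\mathbf 1_\bp^T(g)\,\omega_s(g)\dd g .
\]
The empty chain gives the integral $\Theta(T)$ of Lemma \ref{constant} for $\mathcal P=\{p\}$. A complete chain gives $I_\fo(s;\phi)$.

Suppose that $\bp'=(p_1,\dots,p_{r+1})$ extends $\bp$. Write $V^\circ=W_{r+1}\oplus V^{\circ\circ}$ and $G^{\circ\circ}=\GL(V^{\circ\circ})$. The parabolic subgroup of $\bp'$ is $P'=M'U^\circ U$, where $U^\circ=1+\fu^\circ$ and $\fu^\circ=\mathrm{Hom}(V^{\circ\circ},W_{r+1})$. Let $\Xi'\subset\Xi_\bp$ be the subset on which $w=1\in W_{r+1}$ and $X^\circ$ restricts to multiplication by $t$ on $W_{r+1}$. It consists of the triples
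\begin{equation}\label{Xiprime}
(X_{\bp'}+X^{\circ\circ}+Z^\circ,\ Y_{\bp'},\ e)
\end{equation}
with $Z^\circ\in\fu^\circ(F)$, $X^{\circ\circ}\in\fg^{\circ\circ}(F)$ and $p_1\cdots p_{r+1}\,p_{X^{\circ\circ}}=p$. Put
\[
\mathcal Y=G^{\circ\circ}(F)U^\circ(F)U(\A)\backslash G(\A).
\]

\begin{lemma}\label{error}
Fix $\sigma>c$. The integral $\Theta_\bp(T)$ converges when $\phi_P$ and $\omega_s$ are replaced by their absolute values, and
\[
\int_{\mathcal Y}\ \sum_{\xi\in\Xi'}|\phi_P(g;\xi)|\,\big|\mathbf 1_{\bp'}^T(g)-\mathbf 1_\bp^T(g)\big|\,|\det g|^\sigma\dd g\ll e^{-T}.
\]
\end{lemma}

\begin{proof}
We begin with the second assertion. Put $\Gamma=\prod_{j\leq r+1}\GL(W_j)(F)$. If $(A,B,v)\in\Xi'\cdot\gamma$ with $\gamma\in\Gamma$, then for each $j\leq r+1$ the vectors
\begin{equation}\label{words}
vB^{j-1}A^i,\qquad 0\leq i<\deg p_j,
\end{equation}
are the images under $\gamma$ of the standard basis of $W_j$. In particular the sets $\Xi'\cdot\gamma$ are disjoint. By the Iwasawa decomposition for $P'$ and \eqref{equivariance}, the integral equals
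\[
\int_K\int_{[M']}\int_{[U^\circ]}\ \sum_{\xi\in\Xi'\cdot\Gamma}|\phi_P(k;\xi\cdot um)|\,\big|\mathbf 1_{\bp'}^T-\mathbf 1_\bp^T\big|(um)\,\frac{\delta_P(m)}{\delta_{P'}(m)}|\det m|^\sigma\dd u\dd m\dd k .
\]
Write $m=(m_1,\dots,m_{r+1},m^{\circ\circ})$ and $\varrho(m)=\max_{j\leq r+1}\mu^+(m_j)$. Evaluating the monomials \eqref{words} at $\xi\cdot um$ gives the image under $m_j$ of a rational basis of $W_j$. These monomials have degree at most $n$, so Lemma \ref{basic}(b) yields $e^{\varrho(m)}\ll\hgt(\xi\cdot um)^n$. By (S2), the element $um\in M(\A)$ satisfies $|\mu|(um)\leq|\mu|(m)$. Lemma \ref{basic}(a) therefore gives
\[
\frac{\delta_P(m)}{\delta_{P'}(m)}\sum_{\xi\in\Xi'\cdot\Gamma}|\phi_P(k;\xi\cdot um)|\ll e^{c|\mu|(m)-N\varrho(m)} .
\]
By (S2) again, the two characteristic functions differ only if
\[
\mu_{\max}(m^{\circ\circ})\leq T<\mu_{\max}(m_{r+1}).
\]
In that case $\mu^+(m)=\varrho(m)>T$. Take $N=(n+1)\sigma+1$. By \eqref{detbound} the integrand is $O(e^{-(\sigma-c)|\mu|(m)-T})$, and the assertion follows from (S3).

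For the first assertion, run the same argument with $M$, $\Xi_\bp$ and the indices $j\leq r$, and without the variable $u$. If $r=0$, take $\varrho=0$. On the support of $\mathbf 1_\bp^T$ we have $\mu^+(m)\leq T+\varrho(m)$, so the integrand is $O(e^{-(\sigma-c)|\mu|(m)+(n+1)\sigma T})$.
\end{proof}

\begin{proposition}\label{unfolding}
For $\sigma>c$ and every $p$, we have $J_p(s;\phi)=I_p(s;\phi)$.
\end{proposition}

\begin{proof}
Let $\bp$ be an incomplete chain. Split $\Theta_\bp(T)$ according to the monic generator $q$ of the annihilator of $w$ in $F[t]$, where $t$ acts by $X^\circ$.

The case $q=1$ is the case $w=0$. The corresponding triples are fixed by the centre of $G^\circ(\A)$. Use the Iwasawa decomposition and \eqref{equivariance}, and replace $m^\circ$ by $am^\circ$. This shows that their contribution $C_\bp(T)$ satisfies
\begin{equation}\label{periodic}
C_\bp(T+\tau)=\chi_s(a)^{\dim V^\circ}C_\bp(T).
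\end{equation}
It is locally bounded by Lemma \ref{error}.

If $q\neq1$, then $\bp'=(\bp,q)$ is a chain whose product divides $p$. The pair $(X^\circ,w)$ determines the linear embedding $t^i\mapsto w(X^\circ)^i$ of $F[t]/(q)$ in $V^\circ$. The group $G^\circ(F)$ permutes such embeddings transitively. The standard one has stabilizer $G^{\circ\circ}(F)U^\circ(F)$, and the triples which give rise to it are those in $\Xi'$. So the contribution of $q$ is
\[
\int_{\mathcal Y}\ \sum_{\xi\in\Xi'}\phi_P(g;\xi)\,\mathbf 1_\bp^T(g)\,\omega_s(g)\dd g .
\]
By Lemma \ref{error} we may replace $\mathbf 1_\bp^T$ by $\mathbf 1_{\bp'}^T$, with an error $O(e^{-T})$. The new function is left $U^\circ(\A)$-invariant, so we can integrate first over $u=1+L\in[U^\circ]$.

Put $A=X_{\bp'}+X^{\circ\circ}$. The element $u$ acts on the triple \eqref{Xiprime} by adding $[A,L]$ to $Z^\circ$. Poisson summation gives
\[
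\sum_{Z^\circ\in\fu^\circ(F)}\phi_P(ug;A+Z^\circ,Y_{\bp'},e)
=\sum_{B}\phi_{P'}(g;A,Y_{\bp'}+B,e)\,\psi\big(\tr B[A,L]\big),
\]
where $B$ runs over the rational maps $W_{r+1}\to V^{\circ\circ}$. Integration over $L$ retains exactly those $B$ which commute with $A$. These are the maps $t^i\mapsto w'(X^{\circ\circ})^i$ with $w'q(X^{\circ\circ})=0$, so the surviving triples form the set $\Xi_{\bp'}$. We have shown that
\[
\Theta_\bp(T)=C_\bp(T)+\sum_{\bp'}\Theta_{\bp'}(T)+O(e^{-T}),
\]
where $\bp'$ runs over the chains which extend $\bp$ by one term and whose product divides $p$.

Start from the empty chain and iterate. After finitely many steps we obtain
\[
\Theta(T)=I_p(s;\phi)+\sum_{\bp\ \mathrm{incomplete}}C_\bp(T)+O(e^{-T}).
\]
Now apply \eqref{periodic} and Lemma \ref{constant}.
\end{proof}

\begin{proposition}\label{convergence}
For $\sigma>1$ the integrals \eqref{IoM} and their sum over all $\fo$ converge absolutely and locally uniformly in $s$.
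\end{proposition}

\begin{proof}
For a Schwartz function $\varphi\geq0$ on $\fg(\A)\times V(\A)$ put
\[
R_n(s;\varphi)=\sum_p\int_{G(\A)}\varphi\big((X_{(p)},e)\cdot g\big)|\det g|^s\dd g .
\]
This is the contribution to $I(s;\varphi,1)$ of the chains of length one.

Consider the complete chains with given degrees $n_1,\dots,n_r$. For $v\in W_1$, the maps $(A,B,v)\mapsto(A|_{W_j},vB^{j-1})$ are polynomial. The supremum of $|\phi_P(k;\cdot)|^{1/r}$ over $k$ and over the fibres of such a map is therefore dominated by a Schwartz function $\varphi_j\geq0$. Thus
\[
|\phi_P(k;A,B,v)|\leq\prod_{j=1}^r\varphi_j(A|_{W_j},vB^{j-1}),
\]
and the total contribution of these chains, with absolute values inside \eqref{IoM}, is $O\big(\prod_jR_{n_j}(\sigma;\varphi_j)\big)$.

It remains to prove that $R_n(\sigma;\varphi)<\infty$ for $\sigma>1$, which we do by induction on $n$. The inductive hypothesis and the bound just obtained show that the chains of length at least two contribute to $I(s;\varphi,1)$ a function $R'(s)$ holomorphic for $\sigma>1$. By Propositions \ref{continuation} and \ref{unfolding}, $R_n(s;\varphi)$ converges for $\sigma>c$, and equals $J(s;\varphi,1)-R'(s)$ there. This difference is holomorphic for $\sigma>1$.

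Now $R_n$ is the Mellin transform of a positive measure on $\R_{>0}$. The part coming from $|\det g|\geq1$ converges for all $s$. By Landau's theorem, the abscissa of convergence of the other part, if finite, is a singular point. It is therefore at most $1$.
\end{proof}

From now on $I_p$ and $I$ also denote the continuations $J_p$ and $J$.

\section{Divisibility by zeta functions}\label{sec:zeros}

Until Theorem \ref{main}, assume that $F$ has characteristic $0$ or greater than $n$. The order at $s_0$ of a meromorphic family of distributions is the minimum of its orders on all test functions.

\paragraph{Descent to centralizers}
Let $p=\prod_iq_i^{m_i}$ with the $q_i$ distinct, monic and irreducible. The fields $E_i=F[t]/(q_i)$ are separable over $F$. Let $I^{(i)}(s)$ be the distribution $I_{t^{m_i}}(s)$ for $\mathfrak{gl}(m_i)$ over $E_i$, formed with $\psi\circ\tr_{E_i/F}$ and $\chi\circ\mathrm N_{E_i/F}$.

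\begin{lemma}\label{descent}
For every $s_0$, we have $\ord_{s_0}I_p\geq\sum_i\ord_{s_0}I^{(i)}$.
\end{lemma}

\begin{proof}
By continuity it suffices to consider functions $\phi$ whose support projects into a compact set $\mathcal C\subset\fg(\A)$. Fix a semisimple $S\in\fg(F)$ with $p_S=p$. Its centralizer is $H=\prod_i\mathrm{Res}_{E_i/F}\GL(m_i)$, which acts on $V=\bigoplus_iE_i^{m_i}$. Choose $\varsigma\in F[t]$ such that $\varsigma(X)$ is the semisimple part of every matrix $X$ with characteristic polynomial $p$, over any extension of $F$.

Let $\sigma>1$, and let $\fo$ have invariant factors $p_j=\prod_iq_i^{m_{ij}}$ with product $p$. Translate the data of Definition \ref{def} by $G(F)$ to data $(P,X,Y,e)$ with $\varsigma(X)=S$. Then $Y$ commutes with $S$. Put $U_H=U\cap H$.

The decomposition $\fu=\fu_H\oplus[S,\fu]$ respects the grading of $\fu$ by block diagonals, and $\mathrm{ad}\,X$ is invertible on the second summand. Proceeding one degree at a time, as in \cite[Lemma 2.2]{A78}, and using the product formula for the Jacobians, we get
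\[
\int_{\fu(\A)}\eta(X+Z)\dd Z=\int_{U_H(\A)\backslash U(\A)}\int_{\fu_H(\A)}\eta\big(u^{-1}(X+Z)u\big)\dd Z\dd u
\]
for integrable functions $\eta$. Since $U$ fixes $e$ and preserves the function $X+Z\mapsto\tr YZ$, it follows that
\begin{equation}\label{descended}
I_\fo(s;\phi)=\int_{U_H(\A)\backslash G(\A)}\Big(\int_{\fu_H(\A)}\phi\big((X+Z,e)\cdot g\big)\overline\psi(\tr YZ)\dd Z\Big)\omega_s(g)\dd g,
\end{equation}
provided that the outer integral converges absolutely.

For $Z\in\fu_H(\A)$ we have $\varsigma(X+Z)=S$. So the inner integral vanishes unless $g^{-1}Sg\in\varsigma(\mathcal C)$. This condition defines a compact subset of $H(\A)\backslash G(\A)$, because the orbit of $S$ is closed and $G\to H\backslash G$ is Zariski locally trivial. Choose $\beta\geq0$ in $C_c(G(\A))$ such that $\int_{H(\A)}\beta(hg)\dd h=1$ on this subset. For $X'\in\mathfrak h(\A)$ and $v\in V(\A)$ put
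\[
\phi^g(X',v)=\phi\big((S+X',v)\cdot g\big),\qquad
\phi_s^H=\int_{G(\A)}\beta(g)\,\omega_s(g)\,\phi^g\dd g .
\]
Then $\phi_s^H$ is an entire family of Schwartz functions, and it does not depend on $\fo$.

Let $x$ act by $X-S$. Then $F[t]/(p_j)=\bigoplus_iE_i[x]/(x^{m_{ij}})$, compatibly with the unit elements and the natural surjections. Hence $(P\cap H,X-S,Y,e)$ is the product over $i$ of the data attached to the chains $(x^{m_{i1}},x^{m_{i2}},\dots)$ over $E_i$, with constant terms omitted. Let $I_\fo^H(s)$ be the tensor product of the corresponding nilpotent integrals. The right side of \eqref{descended} is
\[
\int_{G(\A)}\beta(g)\,\omega_s(g)\,I_\fo^H(s;\phi^g)\dd g=I_\fo^H(s;\phi_s^H).
\]
It converges absolutely by the majorization in Proposition \ref{convergence}, since $\phi^g$ stays in a bounded set for $g$ in the support of $\beta$.

As $\fo$ varies, each tuple of nilpotent classes occurs exactly once. Therefore
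\[
I_p(s;\phi)=\Big(\bigotimes_iI^{(i)}(s)\Big)(\phi_s^H).
\]
This identity continues to all $s$. A tensor product of holomorphic families of tempered distributions is holomorphic, and the lemma follows.
\end{proof}

\paragraph{The nilpotent contribution}
Write $\fg=F\cdot1\oplus\mathfrak{sl}(n)$, an orthogonal decomposition for the trace form. Let $h\in\cS(\A)$ and $\phi_0\in\cS(\mathfrak{sl}_n(\A)\times V(\A))$. For $b\in F$, use the basis $(t-b)^i$ of $F[t]/((t-b)^{n_j})$ in Definition \ref{def}. This shows that
\begin{equation}\label{scalar}
I_{(t-b)^n}(s;h\otimes\phi_0)=h(b)\,\cN(s;\phi_0),
\end{equation}
where $\cN$ is a meromorphic family of distributions independent of $b$ and $h$. For $\sigma>1$ it is a sum of terms $\cN_\fo$ indexed by the nilpotent classes. Define the unitary dilation
\[
\mathsf R\phi_0(X,v)=|a|^{(n^2-1)/2}\phi_0(aX,v).
\]
The Fourier transform on $\mathfrak{sl}_n(\A)$ satisfies $\widehat{\mathsf R\phi_0}=\mathsf R^{-1}\widehat{\phi_0}$.

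\begin{lemma}\label{uncertainty}
Let $n\geq2$ and $0\leq\re s_0\leq1$. The first non-zero Laurent coefficient of $\cN$ at $s_0$ cannot be invariant under $\phi_0\mapsto\widehat{\phi_0}$.
\end{lemma}

\begin{proof}
Let $\fo$ have chain $\bp=(t^{n_1},\dots,t^{n_r})$, and put
\[
\ell=\sum_j\binom{n_j}2,\qquad \ell'=\sum_j(j-1)n_j .
\]
Then $\dim\fu=\binom n2-\ell$. Replacing $\phi(X,v)$ by $\phi(aX,v)$ replaces $\phi_P(k;A,B,v)$ by $|a|^{-\dim\fu}\phi_P(k;aA,a^{-1}B,v)$. Let $d\in M(\A)$ multiply $t^i\in W_j$ by $a^{i-j+1}$. Then
\[
(aX_\bp,a^{-1}Y_\bp,e)=(X_\bp,Y_\bp,e)\cdot d,\qquad \det d=a^{\ell-\ell'} .
\]
So \eqref{IoM} gives, for $\sigma>1$,
\[
\cN_\fo(s)\circ\mathsf R=\lambda_\fo(s)\,\cN_\fo(s),\qquad
\lambda_\fo(s)=|a|^{(n-1)/2+\ell}\chi_s(a)^{\ell'-\ell}.
\]
Put $Q_s(x)=\prod_\fo(x-\lambda_\fo(s))$. Then $\cN(s)\circ Q_s(\mathsf R)=0$ for $\sigma>1$, and hence for all $s$. The first non-zero Laurent coefficient $D$ at $s_0$ therefore satisfies $D\circ Q_{s_0}(\mathsf R)=0$. If $D$ were Fourier invariant, it would also satisfy $D\circ Q_{s_0}(\mathsf R^{-1})=0$. But with $\sigma_0=\re s_0$ we have
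\[
|\lambda_\fo(s_0)|=|a|^{(n-1)/2+(1-\sigma_0)\ell+\sigma_0\ell'}>1 .
\]
Thus $Q_{s_0}(x)$ and $Q_{s_0}(x^{-1})$ generate the unit ideal of $\C[x,x^{-1}]$. This would force $D=0$.
\end{proof}

\begin{proposition}\label{order}
For every $p$ and $s_0$ we have $\ord_{s_0}I_p\geq\kappa_n(s_0)$, and $\ord_{s_0}I=\kappa_n(s_0)$.
\end{proposition}

\begin{proof}
Write $\kappa=\kappa_n(s_0)$. If $\re s_0\notin[0,1]$, then $\kappa=0$ and the inequality follows from Proposition \ref{continuation}. Otherwise we use induction on $n$, for all pairs $(F,\chi)$ at once. For $n=1$ the $I_p$ are Tate integrals.

Let $n\geq2$, and suppose first that $p$ is not of the form $(t-b)^n$. Then all the $m_i$ are less than $n$. By induction there are \'etale $E_i$-algebras $E_i'$ of degree $m_i$ with $\ord_{s_0}I^{(i)}\geq\ord_{s_0}\Lambda_{E_i'}(s,\chi)$. Their product is an \'etale $F$-algebra of degree $n$. So Lemma \ref{descent} gives $\ord_{s_0}I_p\geq\kappa$. By Proposition \ref{continuation} and Cauchy's formula, the sum $I'$ of all these $I_p$ also has order at least $\kappa$.

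Choose $h$ with $\sum_{b\in F}h(b)=1$. By Poisson summation its Fourier transform has the same property. Apply \eqref{symmetries} and \eqref{scalar} to $\phi=h\otimes\phi_0$. We obtain
\[
\cN(s;\phi_0)-\cN(s;\widehat{\phi_0})=I'(s;\widehat\phi)-I'(s;\phi).
\]
Hence every Laurent coefficient of $\cN$ of order less than $\kappa$ is Fourier invariant. By Lemma \ref{uncertainty} these coefficients all vanish. This completes the induction, and summing over $p$ gives $\ord_{s_0}I\geq\kappa$.

For the reverse inequality, choose $E$ with $\ord_{s_0}\Lambda_E(s,\chi)=\kappa$. As $F$ is infinite, $E=F[t]/(p)$ for a separable polynomial $p$. There is one class with this characteristic polynomial. With $X=X_{(p)}$ we have
\[
I_p(s;f\otimes\Phi)=\int_{\A_E^\times\backslash G(\A)}f(g^{-1}Xg)\Big(\int_{\A_E^\times}\Phi(eyg)\,\omega_s(yg)\dd^\times y\Big)\dd g .
\]
The inner integral is a Tate integral. Its quotient by $\Lambda_E(s,\chi)$ is entire in $s$ and continuous in $(s,g)$, and $\Phi$ can be chosen so that this quotient is non-zero at $(s_0,1)$. The orbit map embeds $\A_E^\times\backslash G(\A)$ as a closed subset of $\fg(\A)$. So if $f\geq0$ has sufficiently small compact support near $X$, and $f(X)>0$, then $I_p(s;f\otimes\Phi)$ has order exactly $\kappa$. Since $F^n$ is discrete in $\A^n$, no other characteristic polynomial contributes to $I(s;f\otimes\Phi)$ once the support is small enough.
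\end{proof}

\begin{theorem}[Twisted mirabolic trace formula for $\mathfrak{gl}(n)$]\label{main}
Let $F$ be any global field, $\chi$ a unitary Hecke character and $\phi\in\cS(\fg(\A)\times V(\A))$.
\begin{itemize}
\item[(i)] The series $I(s;\phi,\chi)=\sum_\fo I_\fo(s;\phi,\chi)$ converges absolutely for $\re s>1$. The functions $I_p$ and $I$ continue meromorphically to $\C$, with no poles off the lines $\re s=0$ and $\re s=1$. The expansion $I=\sum_pI_p$ converges absolutely and locally uniformly outside a discrete subset of these lines.
\item[(ii)] We have $I(s;\phi,\chi)=I(s;\widehat\phi,\chi)$, and for every $p$
\[
I_p(s;\phi,\chi)=I_p(1-s;\phi^\dagger,\chi^{-1}).
\]
\item[(iii)] Suppose that $F$ has characteristic $0$ or greater than $n$. Then the quotients $I_p(s;\phi,\chi)/\Lambda_n(s,\chi)$ and $I(s;\phi,\chi)/\Lambda_n(s,\chi)$ are entire. As $\phi$ varies, the latter have no common zero. Moreover
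\[
I(s;\phi,\chi)=\sum_{[E:F]=n}e_E(s)\,\Lambda_E(s,\chi)
\]
for some entire functions $e_E$. The sum runs over \'etale algebras and converges locally uniformly away from the poles of $\Lambda_n(s,\chi)$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) follows from Propositions \ref{continuation}, \ref{unfolding} and \ref{convergence}, and part (ii) is \eqref{symmetries}. The assertions about the quotients in (iii) restate Proposition \ref{order}.

For the expansion, enumerate the entire functions $\Lambda_E/\Lambda_n$ as $u_1,u_2,\dots$, rescaled so that $|u_j(s)|\leq1$ for $|s|\leq j$. They have no common zero, and $u_1$ has countably many zeros. By Baire's theorem there is a sequence $(c_j)\in\ell^1$ such that $u=\sum c_ju_j$ vanishes at no zero of $u_1$. Then $Au_1+Bu=1$ for some entire functions $A$ and $B$. Multiply this identity by $I=(I/\Lambda_n)\Lambda_n$.
\end{proof}

\begin{remark}
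Let $F$ be a number field, and normalize $\chi$ to be trivial on $\R_{>0}$. If $\chi$ has order $d\leq n$, then $I(s)$ can have poles only at $s=0$ and $s=1$, and their maximal order is exactly $\lfloor n/d\rfloor$. For all other $\chi$, the function $I(s)$ is entire.

Proposition 4.3 of \cite{Ch20} states a product formula, in terms of hook lengths, for each individual $I_\fo(s)$. That formula is neither used nor reproved here. To the left of $\re s=1$ our results concern the finite sums $I_p(s)$.
\end{remark}

\appendix
\section{Appendix: Adjoint $L$-functions}

\paragraph{Rapidly decreasing kernels}
In this appendix $F$ is a number field and $\chi$ is trivial on $\R_{>0}$. For $\Phi\in\cS(V(\A))$ let
\[
\Eis(g,s;\Phi,\chi)=\int_{\A^\times/F^\times}\ \sum_{0\neq v\in V(F)}\Phi(zvg)\,\omega_s(zg)\dd^\times z .
\]
Let $f$ be a Schwartz function on the group $G(\A)$. Write $f=f_\Sigma\otimes\mathbf 1_{G(\widehat O^\Sigma)}$, where $\Sigma$ is a finite set of places containing the archimedean ones. The extension of $f_\Sigma$ by zero is a Schwartz function on $\fg(F_\Sigma)$. Put
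\[
\widetilde f=f_\Sigma\otimes\mathbf 1_{\fg(\widehat O^\Sigma)},\qquad \cK_G(g;f)=\sum_{\gamma\in G(F)}f(g^{-1}\gamma g).
\]
Let $\mathcal P$ be the set of monic polynomials of degree $n$ whose constant term is a $\Sigma$-unit.

\begin{proposition}\label{group}
If $\cK_G(g;f)$ is rapidly decreasing on $\A^\times G(F)\backslash G(\A)$, then
\[
\int_{\A^\times G(F)\backslash G(\A)}\cK_G(g;f)\Eis(g,s;\Phi,\chi)\dd g=\sum_{p\in\mathcal P}I_p(s;\widetilde f\otimes\Phi,\chi).
\]
In particular the left side is an entire multiple of $\Lambda_n(s,\chi)$.
\end{proposition}

\begin{proof}
We have $\sum_{p\in\mathcal P}\theta_p(g;\widetilde f\otimes\Phi)=\cK_G(g;f)\sum_{v\in V(F)}\Phi(vg)$. Apply Lemma \ref{constant} with $\sigma$ large. The term $v=0$ contributes a function of type $C_n(T)$, since $\cK_G$ is invariant under the centre. By dominated convergence, the contribution of the other terms tends to the left side of the identity as $T\to\infty$. The identity then continues to all $s$, and the last assertion follows from Propositions \ref{continuation} and \ref{order}.
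\end{proof}

\paragraph{Rankin--Selberg integrals}
Let $\pi$ be a unitary cuspidal automorphic representation of $G(\A)$, with central character $\eta$. We use two published results.
\begin{itemize}
\item For every $f_0\in\cS(G(\A))$ there is $f_1\in\cS(G(\A))$ such that $\pi(f_1)=\pi(f_0)$ and right convolution by $f_1$ maps $L^2([G],\eta)$ into $\pi$. This is \cite[Theorem 1.1]{BLZZ21}, combined with multiplicity one and the classification theorem of \cite{JS81}.
\item For every $s_0$ there are $K$-finite $\varphi_1,\varphi_2\in\pi$ and $\Phi\in\cS(V(\A))$ such that the quotient of
\begin{equation}\label{RS}
\int_{\A^\times G(F)\backslash G(\A)}\varphi_1(g)\overline{\varphi_2(g)}\Eis(g,s;\Phi,\chi)\dd g
\end{equation}
by the completed $L$-function $\Lambda(s,(\pi\otimes\chi)\times\widetilde\pi)$ is holomorphic and non-zero at $s_0$. This follows from the Euler factorization in \cite{JS81} and the local theory of \cite{JPSS83,J09}.
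\end{itemize}

\begin{theorem}\label{rankin}
For every $n$, $\pi$ and $\chi$, the quotient $\Lambda(s,(\pi\otimes\chi)\times\widetilde\pi)/\Lambda_n(s,\chi)$ is entire.
\end{theorem}

\begin{proof}
Fix $s_0$, and choose $\varphi_1$, $\varphi_2$ and $\Phi$ as above. Since $\pi$ is irreducible and admissible, there is $f_0\in C_c^\infty(G(\A))$ for which $\pi(f_0)$ is the operator $\varphi\mapsto(\varphi,\varphi_2)\varphi_1$. Choose $f_1$ as above. Convolution by $f_1$ preserves the orthogonal complement of $\pi$, and therefore annihilates it. Comparing kernels gives
\[
\int_{\mathcal F}\ \sum_{\gamma\in G(F)}f_1(zx^{-1}\gamma y)\,\eta(z)\dd^\times z=\varphi_1(x)\overline{\varphi_2(y)} .
\]
Here $\mathcal F$ is a fundamental domain for $\A^\times/F^\times$, taken to be the product of $\R_{>0}$ and a relatively compact set. Choose $b\in C_c^\infty(\R_{>0})$ with $b(1)=1$, and put
\[
f(g)=b(|\det g|)\int_{\mathcal F}f_1(zg)\,\eta(z)\dd^\times z .
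\]
When $|\det g|$ is confined to a compact subset of $\R_{>0}$, the function $f_1(zg)$ and its derivatives decrease rapidly in $z\in\mathcal F$ and $g$ jointly. Hence $f\in\cS(G(\A))$. By construction $\cK_G(g;f)=\varphi_1(g)\overline{\varphi_2(g)}$, which is rapidly decreasing. Proposition \ref{group} shows that \eqref{RS} has order at least $\kappa_n(s_0)$ at $s_0$, and so the same is true of the $L$-function.
\end{proof}

\begin{corollary}\label{adjoint}
Suppose that $\Lambda_E(s,\chi)/\Lambda_F(s,\chi)$ has no pole in $0<\re s<1$ for every field extension $E/F$ of degree at most $n$. Then for every unitary cuspidal representation $\pi$ of $\GL_n(\A)$, the function
\[
\Lambda(s,\pi,\mathrm{Ad}\otimes\chi)=\frac{\Lambda(s,(\pi\otimes\chi)\times\widetilde\pi)}{\Lambda_F(s,\chi)}
\]
is entire, except for simple poles at $s=0$ and $s=1$ when $\chi\neq1$ and $\pi\otimes\chi\simeq\pi$.
\end{corollary}

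\begin{proof}
In the open strip all the Hecke $L$-functions are holomorphic. So the hypothesis gives $\kappa_n(s_0)\geq\ord_{s_0}\Lambda_F(s,\chi)$ there, and Theorem \ref{rankin} applies. Outside the open strip the denominator has no zeros. The numerator has simple poles at $0$ and $1$ if $\pi\otimes\chi\simeq\pi$, and has no other poles. For $\chi=1$ these are cancelled by the poles of the denominator.
\end{proof}

\begin{remark}
For $n\leq4$ the hypothesis is known, since the Galois closures are solvable, and Corollary \ref{adjoint} recovers the main theorem of \cite{Y21}. For general $n$, combine it with Yang's converse \cite[Theorem B]{Y26}. It follows that $\zeta_E/\zeta_F$ is entire for all extensions of degree at most $n$ if and only if $\Lambda(s,\pi,\mathrm{Ad})$ is entire for all unitary cuspidal representations $\pi$ of $\GL_m(\A)$ with $m\leq n$.
\end{remark}

\end{document}
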